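\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\fE}{\mathfrak E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks

\title{Convergence to equilibrium in one-dimensional lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider finite range exclusion processes with speed change on $\Z$ that preserve the Bernoulli measures and allow every nearest neighbour exchange in at least one direction. We prove that from every translation ergodic initial law such a process converges to the Bernoulli measure of the same density, weakly and in specific entropy. We assume neither attractivity, nor reversibility, nor convexity of the flux. The proof bounds the production of a large family of Lax entropies by the dissipation of the thermodynamic entropy. It uses the conditional probability of a site given all sites to its left, and an induction on scales.
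\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
A conservative particle system has a family of equilibria indexed by the density. A basic ergodic question is whether a spatially homogeneous initial state relaxes to the equilibrium of the same density. We study it for exclusion processes with speed change, or driven lattice gases \cite{KLS}, whose equilibria are the Bernoulli measures.

For simple exclusion the question has a long history. The symmetric case follows from duality, see Liggett \cite[Chapter VIII]{Lig}. In one dimension, Andjel \cite{And} treated nearest neighbour jumps and Mountford \cite{Mou} finite range jumps with drift. Bahadoran and Mountford \cite{BM} relaxed the translation invariance of the initial law, and Mountford and Prabhakar \cite{MP} proved the analogous result for queues in series. These asymmetric results rely on attractivity, that is, on a coupling that keeps two configurations ordered.

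Attractivity is usually lost when the jump rates depend on the surrounding configuration. The general tool that remains is the entropy method \cite{Hol,GPV,KL}. It shows that the limit points are \emph{mixtures} of Bernoulli measures. It does not exclude that the system separates into ever larger domains of different densities.

In a driven system such domains could have length of order $t$ at time $t$. This is the Euler scale, on which the density should satisfy a conservation law $\partial_tu+\partial_xf(u)=0$. Rezakhanlou \cite{Rez} derived this equation for attractive systems. Without attractivity, the method of Yau \cite{Yau} covers smooth solutions. The stochastic compensated compactness of Fritz, see Fritz and T\'oth \cite{FT}, goes beyond shocks, but it changes the model: in \cite{FT} the symmetric part of the dynamics on $N$ sites is accelerated by a factor much larger than $\sqrt N$.

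Even the conservation law together with the second law of thermodynamics would not answer our question. Let a particle jump from $x$ to an empty site $x+1$ at rate $2-\eta_{x-1}-\eta_{x+2}$, and from $x+1$ to an empty site $x$ at rate $1$. The Bernoulli measures are invariant and $f(\rho)=\rho(1-\rho)(1-2\rho)$. Any profile that takes only the values $\rho$ and $1-\rho$, translated at a suitable constant speed, is a weak solution that conserves the thermodynamic entropy. One has to show that the particle system cannot follow such solutions.

\subsection{Results and methods}
A \emph{move} $\sigma$ is a transposition of two sites of $\Z$. It acts on $\eta\in\{0,1\}^\Z$ by $\eta\mapsto\eta^\sigma$, and we put $\nabla_\sigma\varphi=\varphi\circ\sigma-\varphi$. Fix a finite set $\Sigma_0$ of moves, with rates $c_\sigma\ge0$ that depend on finitely many sites. Let $\Sigma_x$ be the translate by $x$ of these moves and rates. The lattice gas has generator
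\[
 \cL\varphi=\sum_{x\in\Z}\sum_{\sigma\in\Sigma_x}c_\sigma\nabla_\sigma\varphi .
\]
Write $\nu_\rho$ for the Bernoulli product measure of density $\rho$. We make two assumptions.
\begin{itemize}
\item[(A1)] The measure $\nu_{1/2}$ is invariant. (Then every $\nu_\rho$ is, by \eqref{grad} below.)
\item[(A2)] Some $\sigma\in\Sigma_0$ exchanges two neighbouring sites and satisfies $c_\sigma(\eta)+c_\sigma(\eta^\sigma)>0$ whenever $\eta^\sigma\ne\eta$.
\end{itemize}
Totally asymmetric dynamics are allowed. Let $s(\rho)=\rho\log\rho+(1-\rho)\log(1-\rho)$. For a translation invariant law $\mu$, set
\[
 h(\mu)=\lim_{N\to\infty}\frac1N\sum_{\xi\in\{0,1\}^N}\mu(\xi)\log\mu(\xi),
\]
where $\mu(\xi)$ is the probability that $(\eta_1,\dots,\eta_N)=\xi$.

\begin{thm}\label{main}
Assume \textup{(A1)} and \textup{(A2)}. Start the process from a translation invariant ergodic law of density $\rho$, and let $\mu_t$ be its law at time $t$. Then, as $t\to\infty$,
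\[
 h(\mu_t)\to s(\rho)\qquad\text{and}\qquad\mu_t\to\nu_\rho\ \text{ weakly}.
\]
\end{thm}

By ergodic decomposition, a general translation invariant law converges to the mixture of the $\nu_\rho$ given by the distribution of its density.

The solutions in the example conserve $s$, but they do not conserve other functions $B$ of the density. Our main estimate, Theorem \ref{sharp}, bounds the production of $B$ by a constant times the dissipation of $s$, for a large family of $B$. The total dissipation per site is finite, so at late times all these quantities are conserved on the Euler scale. This forces the density to be constant.

The estimate is proved in two stages. Let $p_y$ be the conditional probability that site $y$ is occupied, given all sites to its left. By the chain rule, as in the martingale method of Lu and Yau \cite{LY}, minus the Shannon entropy is $\sum_yEs(p_y)$. We replace $s$ by $B$ in this formula. The time derivative then contains a new error, which is only cubic in $p_{y+1}-p_y$. The Dirichlet form controls this error up to a power of a logarithm.

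We cannot afford that loss, and the second stage removes it by induction on the size of a space-time box. In sub-boxes where the density is nearly constant, one entropy controls the others. The remaining sub-boxes are few by the first stage, and the induction hypothesis is used only there.

Several ideas come from the theory of conservation laws. We use the compensated compactness of Tartar and Murat \cite{Tar,Mur}, including the choice of the flux as an entropy. Lemma \ref{inter} is a version of the interaction identity of Varadhan, as used by Golse and Perthame \cite{GP}. For a convex flux, the fact that one entropy controls the others is due to Panov \cite{Pan}, see also \cite{DOW,KV}. Our local version of it uses one-sided exponential averages, as in Bressan and Shen \cite{BS}.

\subsection{Organization of the paper}
Section \ref{S2} defines entropy production and states the two estimates. Section \ref{S3} studies $p_y$ for a fixed measure. The estimate with the logarithm is proved in Section \ref{S4}, and the sharp one in Section \ref{S5}. Section \ref{S6} proves Theorem \ref{main}.

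\section{Entropy production}\label{S2}

Constants $C,c>0$ may depend on the rates and on fixed functions, but not on the initial law or on the scales. We construct the process from Poisson clocks and use its finite speed of propagation.

After translating $\Sigma_0$, choose $m\ge2$ so that the moves of $\Sigma_x$ and their rates involve only the window $I_x=\{x,\dots,x+m-1\}$. Expand $\sum_{\sigma\in\Sigma_0}(c_\sigma\circ\sigma-c_\sigma)$ in the basis $\prod_{y\in S}(2\eta_y-1)$. Its constant term is zero, and (A1) says that the coefficients sum to zero over the translates of each nonempty $S$. Hence
\begin{equation}\label{grad}
 \sum_{\sigma\in\Sigma_x}(c_\sigma\circ\sigma-c_\sigma)=\gamma_{x+1}-\gamma_x,
\end{equation}
where the $\gamma_x$ are the translates of a function of $\eta_0,\dots,\eta_{m-2}$. Put
\[
 \mathsf j_x=\sum_{\sigma\in\Sigma_x}c_\sigma\nabla_\sigma\sum_{y\in I_x}y\eta_y,\qquad
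 f(\rho)=\nu_\rho(\mathsf j_0),\qquad \hat\gamma(\rho)=\nu_\rho(\gamma_0),\qquad\chi(\rho)=\rho(1-\rho).
\]
Taking the covariance of \eqref{grad} with $\sum y\eta_y$ gives $f=\chi\hat\gamma'$. So the flux $f$ is a polynomial, and it is either zero or of degree at least two.

An \emph{entropy} is a function $B\in C[0,1]$ for which $a=\chi B''$ is smooth on $[0,1]$ and constant near each endpoint. For $B=s$ we have $a=1$. An entropy flux for $B$ is a function $Q$ with $Q'=B'f'$, and that of $s$ is called $q$. We can write
\begin{equation}\label{Q}
 Q=B'f-\Psi,\qquad \Psi'=a\hat\gamma'.
\end{equation}
Both $B$ and $Q$ are H\"older continuous of order $1/2$. We use the notation
\[
 B(u|v)=B(u)-B(v)-B'(v)(u-v),\qquad q(u|v)=q(u)-q(v)-s'(v)(f(u)-f(v)).
\]

Let $u_y=u^k_y$ be the average of $\eta$ over $[y-k,y+k]$. Its exponential average at scale $\ell$ is
\[
 \bar u_y=\sum_{i\ge1}w_iu_{y-i},\qquad w_i=w_i^\ell=\ell^{-1}(1-\ell^{-1})^{i-1},
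 \qquad\text{so that}\quad \bar u_{y+1}-\bar u_y=\frac{u_y-\bar u_y}\ell .
\]
The same average of $f(u)$ is denoted by $\bar f$. These fields are extended to real $y$ as step functions, and an integral without limits is over $(t,y)$. A \emph{tent} of radius $R$ is a function
\[
 \psi(t,y)=(1-|t-t_0|/R)_+\,(1-|y-y_0|/R)_+,\qquad t_0\ge R.
\]
For a smooth function $A$ on $[0,1]$, define the random variable
\begin{multline}\label{Pi}
 \Pi_B(\psi,A)=-\int A(\bar u)\big[B(u)\partial_t\psi+Q(u)\partial_y\psi\big]\\
 -\frac1\ell\int\psi A'(\bar u)\big[Q(u)(u-\bar u)-B(u)(f(u)-\bar f)\big].
\end{multline}
Formally this is $\int\psi A(\bar u)[\partial_tB(u)+\partial_yQ(u)]$. The \emph{production} of $B$ and the \emph{dissipation} are
\[
 \Pi_B(\psi)=\Pi_B(\psi,1)\qquad\text{and}\qquad\cD(\psi)=-\Pi_s(\psi).
\]
They do not depend on $\ell$, and they are at most $CR$ in absolute value. At radius $R$ we always take
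\begin{equation}\label{scales}
 L=\log R,\qquad R^{0.3}\le k\le R^{0.35},\qquad R^{0.99}\le\ell\le R.
\end{equation}
The next two statements are uniform in these parameters, in the centre of the tent, and in the initial law, which is arbitrary.

\begin{prop}\label{lossy}
Fix an entropy $B$, its flux $Q$ and a smooth $A$. For large $R$, each of the following holds with probability at least $1-R^{-0.01}$.
\begin{enumerate}
\item[(i)] $\Pi_s(\psi,A)\le R^{0.99}$, provided $A\ge0$.
\item[(ii)] $|\Pi_B(\psi,A)|\le R^{0.99}$, provided $B$ is affine.
\item[(iii)] $|\Pi_B(\psi,A)|\le L^{15}\cD(\psi)+R^{0.99}$.
\item[(iv)] $\int_{\supp\psi}|u^k-u^{k'}|\le R^{1.9}$, for $k$ and $k'$ as in \eqref{scales}.
\end{enumerate}
\end{prop}

Call an entropy \emph{admissible} if $a\ge0$, $a'f''\le0$, and $\supp a'$ contains no zero of $f''$.

\begin{thm}\label{sharp}
Let $f\ne0$, $n=2\deg f$ and $\alpha=1/(8000n)$. For every admissible $B$ there is a constant $C_*$ such that, when $R$ is a large power of two,
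\[
 \bbP\big\{\Pi_B(\psi)>C_*\cD(\psi)+2R^{1-\alpha}\big\}\le2R^{-0.005}.
\]
\end{thm}

We record one elementary bound. We have $\sum_\sigma\sup|\nabla_\sigma\bar u_y|\le C/\ell$, and with overwhelming probability each relevant clock rings at most $C\theta$ times in every relevant time interval of length $\theta\ge\sqrt R$. Hence, with probability at least $1-R^{-10}$,
\begin{equation}\label{lip}
 |\bar u_y(t)-\bar u_{y'}(t')|\le C\big(|t-t'|+|y-y'|+\sqrt R\big)/\ell\qquad\text{throughout }\supp\psi.
\end{equation}

\section{The predictor}\label{S3}

In this section $\mu$ is a law on $\{0,1\}^\Lambda$, for a finite interval $\Lambda$. Its expectation is $E$ and its $L^2$ norm is $\|\cdot\|$. Let $\cF_y=\sigma(\eta_x:x<y)$. We call $p_y=E[\eta_y|\cF_y]$ the \emph{predictor}. Fix an entropy $B$, and $\delta>0$ such that $a$ is constant on $[0,4\delta]$ and on $[1-4\delta,1]$. Set
\[
 \varkappa_y=|p_{y+1}-p_y|^3\one\{\delta\le p_y\le1-\delta\}+\one\{|p_{y+1}-p_y|\ge\delta/m\}.
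\]

Put $g(p,\eta)=B(p)+B'(p)(\eta-p)$ and $g_y=g(p_y,\eta_y)$. Then
\begin{equation}\label{dg}
 E[g_y|\cF_y]=B(p_y),\qquad\partial_pg(p,\eta)=a(p)(\eta-p)/\chi(p).
\end{equation}
For $B=s$, the sum $\sum_yg_y$ is $\log\mu$. Let $\pi_x$ be the conditional law of the window $I_x$ given $\cF_x$, let $\Phi(z)=z-1-\log z\ge0$, and define
\begin{align*}
 G_x&=\sum_{\sigma\in\Sigma_x}c_\sigma\nabla_\sigma\sum_{y\in I_x}g_y,\qquad\qquad
 \mathsf h_x=\sum_{\sigma\in\Sigma_x}\pi_x\Big(c_\sigma\Phi\Big(\frac{\pi_x\circ\sigma}{\pi_x}\Big)\Big),\\
 \cP_x&=\Psi(p_x)+a(p_x)\big(\pi_x(\gamma_x)-\hat\gamma(p_x)\big)
 +\tfrac12a'(p_x)\sum_{y\in I_x}\nu_{p_x}\big((p_y-p_x)^2\partial_y\gamma_x\big).
\end{align*}
Here $\partial_y\gamma_x$ is the difference between the values of $\gamma_x$ at $\eta_y=1$ and $\eta_y=0$, and $\nu_{p_x}$ integrates over the sites of $I_x$ only. The first lemma says that $G_x$ is a gradient up to a cubic error.

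\begin{lem}\label{local}
Suppose that all $p_y$ lie in $[R^{-50},1-R^{-50}]$, and let $\cE_x=E[G_x-\cP_{x+1}+\cP_x|\cF_x]$. Then $\cE_x=0$ for affine $B$, and $\cE_x=-\mathsf h_x$ for $B=s$. In general,
\[
 |\cE_x|\le CL\Big(\mathsf h_x+\sum_{y\in I_x}E[\varkappa_y|\cF_x]\Big).
\]
\end{lem}

\begin{proof}
Condition on $\cF_x$, and write $p=p_x$ and $\pi=\pi_x$. For affine $B$ we have $G_x=0$, and $\cP_x$ is constant. For $B=s$, we have $\cP_x=\pi(\gamma_x)$ up to a constant, and \eqref{grad} gives
\[
 \pi(G_x)=\sum_\sigma\pi\Big(c_\sigma\log\frac{\pi\circ\sigma}\pi\Big)=\pi(\gamma_{x+1}-\gamma_x)-\mathsf h_x.
\]
Since $\cE_x$ is linear in $B$, we may subtract $a(p)s$ from $B$ and assume that $a(p)=0$. Note that $|g_y|\le CL$, so $|\cE_x|\le CL$. Let $J$ be the set of words on $I_x$ along which $|p_{y+1}-p_y|\ge\delta/m$ for some $y,y+1\in I_x$. Then $\pi(J)\le\sum_{y\in I_x}\pi(\varkappa_y)$. There are three cases.

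Suppose that $p\notin[2\delta,1-2\delta]$. Then $a$ vanishes within distance $2\delta$ of $p$. Off $J$ we therefore have $g_y=g(p,\eta_y)$ and $\cP_{x+1}=\cP_x$. The sum $\sum_yg(p,\eta_y)$ is invariant under the moves, so
\[
 |\cE_x|\le CL\Big(\pi(J)+\sum_\sigma\pi(c_\sigma\one_J\circ\sigma)\Big).
\]
The inequality $1\le2z+C\Phi(z)$, with $z=\pi\circ\sigma/\pi$, bounds the last sum by $C(\pi(J)+\mathsf h_x)$.

Suppose that $p\in[2\delta,1-2\delta]$ and $J\ne\varnothing$. Along a word of $J$, the predictor stays in $[\delta,1-\delta]$ until its first large jump. Hence $\pi(J)\ge\delta^m$, and the bound $|\cE_x|\le CL$ suffices.

Finally, suppose that $p\in[2\delta,1-2\delta]$ and $J=\varnothing$. Every word has probability at least $\delta^m$. So $\epsilon=\max|p_y-p|$, taken over all words and all $y\in I_x$, satisfies $\epsilon^3\le C\sum_y\pi(\varkappa_y)$. Put $b_y=\frac12a'(p)(p_y-p)^2$. By \eqref{dg},
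\[
 g_y=g(p,\eta_y)+b_y\frac{\eta_y-p}{\chi(p)}+O(\epsilon^3).
\]
We have $\pi=\nu_p+O(\epsilon)$, and $b_y$ does not depend on $\eta_y$. Thus \eqref{grad} gives
\begin{equation}\label{Gexp}
 \pi(G_x)=\sum_y\nu_p\big(b_y\partial_y(\gamma_{x+1}-\gamma_x)\big)+O(\epsilon^3).
\end{equation}
For $z\in\{x,x+1\}$, let $\nu_p$ integrate over $I_z$. Then $\hat\gamma'(p)=\sum_y\nu_p(\partial_y\gamma_z)$ and
\[
 \pi_z(\gamma_z)-\hat\gamma(p_z)=\sum_y\nu_p\big((p_y-p_z)\partial_y\gamma_z\big)+O(\epsilon^2).
\]
So the three terms of $\cP_z$ match those of $(p_y-p)^2=(p_z-p)^2+2(p_z-p)(p_y-p_z)+(p_y-p_z)^2$, and
\[
 \cP_z=\Psi(p)+\sum_y\nu_p(b_y\partial_y\gamma_z)+O(\epsilon^3).
\]
Under $\pi$ the variable $\eta_x$ is Bernoulli with mean $p$. Comparison with \eqref{Gexp} gives $\cE_x=O(\epsilon^3)$.
\end{proof}

Next we bound $\varkappa_y$ by the Dirichlet form. Let $\sigma_x$ exchange $x$ and $x+1$, and fix $K$. Let $\mu'$ be the marginal of $\mu$ on the sites up to $x+K$, and put $D_x=\sum_\eta(\sqrt{\mu'\circ\sigma_x}-\sqrt{\mu'})^2$. For a function $\varphi$ of these sites, the Cauchy--Schwarz inequality gives
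\begin{equation}\label{hell}
 |E\nabla_{\sigma_x}\varphi|\le\sqrt{D_x}\,\big(\|\varphi\|+\|\varphi\circ\sigma_x\|\big).
\end{equation}
Let $S_y^j$ be the average of $\eta$ over $[y,y+j)$.

\begin{lem}\label{static}
\textup{(a)} If $2\le j\le K/2$ and $[y-j,y+j]\subset\Lambda$, then
\[
 \|p_y-S_y^j\|^2+\|p_y-S_{y-j}^j\|^2\le\frac Cj+Cj\sum_{|x-y|\le j}D_x.
\]
\textup{(b)} Let $R$ be large and $K=\lceil4R^{0.4}\rceil$. Let $\psi_y\ge0$ vanish within distance $K$ of the ends of $\Lambda$, and put $\psi_x^*=\max_{|y-x|\le K}\psi_y$. Then
\[
 \sum_y\psi_yE\varkappa_y\le CL^{13}\Big(\sum_x\psi^*_xD_x+R^{-1.2}\sum_y\psi_y\Big).
\]
\end{lem}

\begin{proof}
Let $\delta_x$ be the conditional expectation of $\eta_x-\eta_{x+1}$, given the $\sigma_x$-invariant events that depend on sites up to $x+K$. Applying \eqref{hell} to $\eta_x\delta_x$ gives $\|\delta_x\|^2\le4D_x$. Fix $y$ and $j$, and write
\[
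 S=S_y^j,\qquad Y=S-S^j_{y-j},\qquad \mathsf D=j\sum_{|x-y|\le j}D_x,\qquad H=\sum_{x=y}^{y+j-2}E[\delta_x^2|\cF_y]^{1/2}.
\]
Then $\|H\|^2\le4\mathsf D$. The difference $\eta_y-S$ is a combination of the $\eta_x-\eta_{x+1}$, $y\le x\le y+j-2$, with coefficients in $[0,1]$. The corresponding exchanges preserve $S$. Therefore
\begin{equation}\label{HS}
 |p_y-E[S|\cF_y]|\le H,\qquad|\Cov(\eta_y-S,S|\cF_y)|\le H\Var(S|\cF_y)^{1/2}.
\end{equation}

\emph{The tail of $Y$.} Let $\varphi_\tau=\operatorname{sgn}(Y)(|Y|-\tau)_+$ and $P=\mu\{|Y|>\tau-2/j\}$. The variable $Y$ is a combination of the $\eta_{x+1}-\eta_x$, $|x-y+1|<j$, with coefficients in $[0,1]$. All these exchanges preserve $Y$ except $\sigma_{y-1}$, which changes it by at most $2/j$. By \eqref{hell},
\[
 \|\varphi_\tau\|^2\le E[Y\varphi_\tau]\le2\|\varphi_\tau\|\sum_{|x-y|\le j}\sqrt{D_x}+\frac2j\sqrt{D_{y-1}P}+\frac{2P}j.
\]
Thus $\|\varphi_\tau\|^2\le C\mathsf D+6P/j$. Taking $\tau=0$ and using \eqref{HS} proves (a). For $\tau\ge\Delta:=6/\sqrt j$, Chebyshev's inequality gives $P\le j\|\varphi_{\tau-\Delta}\|^2/16$. So $\|\varphi_\tau\|^2\le C\mathsf D+\frac38\|\varphi_{\tau-\Delta}\|^2$, and iteration yields
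\begin{equation}\label{tail}
 \|\varphi_\tau\|^2\le C\mathsf D+R^{-10}\qquad\text{for }\tau=L^2/\sqrt j.
\end{equation}
We keep this value of $\tau$.

\emph{Large jumps.} Take $j=\lceil L^5\rceil$. We have $|p_y-S_{y-j}^j|\le H+\tau+E[|\varphi_\tau|\,|\cF_y]$, and $S^j_{y-j}$ changes by at most $1/j$ when $y$ increases by one. Hence
\[
 \mu\{|p_{y+1}-p_y|\ge\delta/m\}\le Cj\sum_{|x-y|\le j+1}D_x+CR^{-10}.
\]
This bounds the second term of $\varkappa_y$ as required.

\emph{Small jumps.} Let $v_y=\Cov(\eta_y,\eta_{y+1}|\cF_y)$. Then
\[
 p_{y+1}-p_y=v_y\frac{\eta_y-p_y}{\chi(p_y)}-E[\delta_y|\cF_y],
\]
so it remains to bound $E|v_y|^3$. For $x>y$ let $b_{y,x}=\Cov(\eta_y,\delta_x|\cF_y)$, and put $e_y=\sum_{y<x<y+j-1}|b_{y,x}|$. The martingale $y\mapsto E[\delta_x|\cF_y]$ has increments $b_{y,x}(\eta_y-p_y)/\chi(p_y)$. So $\sum_{y<x}\|b_{y,x}\|^2\le4D_x$, and
\begin{equation}\label{bessel}
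 \sum_y\psi_y\|e_y\|^2\le4j\sum_x\psi_x^*D_x.
\end{equation}
For $1\le i<j$, the covariance $\Cov(\eta_y,\eta_{y+i}|\cF_y)$ differs from $v_y$ by at most $e_y$. Average over $i$ and use \eqref{HS}. This gives
\[
 \tfrac12|v_y|\le j^{-1}+e_y+V+H\sqrt V,\qquad V=\Var(S|\cF_y)\le2\tau^2+2E[\varphi_\tau^2|\cF_y].
\]
Let $O_{y,j}$ be the event that one of $E[\varphi_\tau^2|\cF_y]$, $H^2$ and $e_y$ exceeds $1/j$. Off this event, $|v_y|\le CL^4/j$. By \eqref{tail} and \eqref{bessel},
\[
 \sum_y\psi_y\,\mu(O_{y,j})\le Cj^3\sum_x\psi_x^*D_x+R^{-9}\sum_y\psi_y.
\]
Let $j$ run over the powers of two in $[2,R^{0.4}]$. Considering the smallest $j$ for which $O_{y,j}$ occurs, we get $|v_y|^3\le CL^{12}(R^{-1.2}+\sum_jj^{-3}\one_{O_{y,j}})$. There are at most $L$ values of $j$, and (b) follows.
\end{proof}

\section{A bound with a logarithmic loss}\label{S4}

This section proves Proposition \ref{lossy}. We estimate the conditional mean of $\Pi_B(\psi,A)$ given an arbitrary event that is not too rare.

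By the Markov property, we may take $t_0=R$ and $|y_0|\le1$. Let $\Lambda=[-RL^2,RL^2]\cap\Z$, and let $\Lambda'$ be its middle half. Suppress the moves of $\Sigma_x$ when $I_x\not\subset\Lambda$, and put $\eta=0$ outside $\Lambda$. Except with probability $R^{-10}$, this does not affect $\Lambda'$ before time $2R$, and so changes \eqref{Pi} by $O(1)$. Replacing the integral in $y$ by a lattice sum changes \eqref{Pi} by $O(R/\ell)$. We make both changes.

\subsection*{Step 1: conditioning}
Let $\fE$ be an event with $\bbP(\fE)\ge\frac13R^{-0.01}$. Mark the sites of $\Lambda$ independently with probability $R^{-50}$, once and for all. Let $\tilde\eta(t)$ be $\eta(t)$ with the marked sites flipped. We apply Section \ref{S3} to the law $\mu=\mu(t)$ of $\tilde\eta(t)$ given $\fE$.

Flipping one site changes any marginal of $\mu$ by a factor of at most $R^{50}-1$. So Lemma \ref{local} applies. Also, the likelihood ratio $z$ of a move, for a marginal or a conditional law of $\mu$, satisfies
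\begin{equation}\label{logz}
 |\log z|\le CL,\qquad(\log z)^2\le CL\,\Phi(z).
\end{equation}
The law $\mu(t)$ is Lipschitz in $t$. If $\Gamma_t(\eta)$ is Lipschitz in $t$ and bounded by $R^3$, then
\begin{equation}\label{dynkin}
 \Big|E\Gamma_{2R}-E\Gamma_0-\int_0^{2R}E(\partial_t+\cL)\Gamma\,dt\Big|
 \le R^{0.006}\Big(1+\int_0^{2R}\sum_\sigma Ec_\sigma(\nabla_\sigma\Gamma)^2dt\Big)^{1/2}.
\end{equation}
Indeed, let $X$ be the final value of the Dynkin martingale of $\Gamma_t(\tilde\eta(t))$, and let $\langle X\rangle\le R^{10}$ be its predictable quadratic variation. By stopping, $\bbE[X^2;\langle X\rangle\le2^i]\le2^i$ for each $i$. Hence $\bbE[X^2/(1+\langle X\rangle)]\le CL$, and
\[
 \bbE[|X|\,|\fE]^2\le\frac{CL}{\bbP(\fE)}\,\bbE[1+\langle X\rangle|\fE].
\]
With probability at least $1-R^{-48}$ there is no mark. Then the jump part of the drift and the quadratic variation are given by the expressions in \eqref{dynkin}. The opposite event contributes $O(1)$.

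\subsection*{Step 2: the total dissipation}
For $\sigma\in\Sigma_x$ and $y\ge x+m$, we say that $\sigma$ is \emph{far} from $y$ and put $\mathsf k_{\sigma,y}=s(p_y|p_y\circ\sigma)\ge0$. In this case $c_\sigma$ is $\cF_y$-measurable, and
\begin{equation}\label{far}
 E[\nabla_\sigma g_y|\cF_y]=-B(p_y|p_y\circ\sigma),\qquad|B(p_y|p_y\circ\sigma)|\le\|a\|_\infty\mathsf k_{\sigma,y}.
\end{equation}
Define
\[
 \mathsf d_y=E\mathsf h_y+\sum_{\sigma\text{ far from }y}E[c_\sigma\mathsf k_{\sigma,y}].
\]
The chain rule gives $\sum_y\mathsf d_y=\sum_\sigma Ec_\sigma\Phi(\mu\circ\sigma/\mu)$. By \eqref{grad}, $E\cL\log\mu=-\sum_y\mathsf d_y+O(1)$. Also $E\partial_t\log\mu=0$. So \eqref{logz} and \eqref{dynkin} with $\Gamma=\log\mu$ yield
\begin{equation}\label{total}
 \int\mathsf d\le CRL^2+R^{0.006}\Big(1+CL\int\mathsf d\Big)^{1/2},\qquad\text{hence}\qquad\int\mathsf d\le CRL^2.
\end{equation}
Take $K=\lceil4R^{0.4}\rceil$. Since $(\sqrt z-1)^2\le\Phi(z)$, assumption (A2) and the chain rule give
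\begin{equation}\label{Dd}
 D_x\le C\Big(E\mathsf h_{x'}+\sum_{x'+m\le y\le x+K}E[c_{\sigma_x}\mathsf k_{\sigma_x,y}]\Big),
\end{equation}
where $\sigma_x\in\Sigma_{x'}$ is the translate of the move in (A2).

\subsection*{Step 3: local equilibrium}
Write $[Z]=R^{-2}\int_0^{2R}\sum_{y\in\Lambda'}E|Z_y|\,dt$. Apply Lemma \ref{static}(a) to blocks of length between $k$ and $9k$, and use \eqref{total} and \eqref{Dd}. For $|i|\le4k$, both $p_y$ and $p_{y+i}$ can be compared with $p_{y-5k}$ through such a block, at cost $L^CR^{-0.15}$. We get
\begin{equation}\label{close}
 [p_y-p_{y+i}]+[p_y-u_{y+i}]\le R^{-1/7}\qquad\text{for }|i|\le3k.
\end{equation}
With $\fE$ the whole space, this and Markov's inequality prove (iv).

Let $\epsilon_x=E[\max_{y\in I_x}|p_y-p_x|\,|\cF_x]$, so that $[\epsilon]\le CR^{-1/7}$. The total variation distance between $\pi_x$ and $\nu_{p_x}$ is at most $m\epsilon_x$. Hence
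\begin{equation}\label{means}
 \cP_x=\Psi(p_x)+O(\epsilon_x),\qquad E[\mathsf j_x|\cF_x]=f(p_x)+O(\epsilon_x).
\end{equation}
The variables $\mathsf j_x-E[\mathsf j_x|\cF_x]$ are orthogonal at distance $m$ or more. So the average $\mathsf J_y$ of $\mathsf j$ over $[y-k,y+k]$ satisfies $[\mathsf J-f(u)]\le CR^{-1/7}$. Finally, for $y\in I_x$ and $\sigma\in\Sigma_x\cup\{\mathrm{id}\}$,
\begin{equation}\label{gclose}
 E\big[|g_y\circ\sigma-g(p_x,\eta^\sigma_y)|\,\big|\cF_x\big]\le CL\epsilon_x^{1/3}.
\end{equation}
To see this, we may assume that $\theta=\epsilon_x^{1/3}$ is small. The words with $\nu_{p_x}(\eta)<\theta$ have total $\pi_x$-mass at most $C\theta$. For any other word, $\pi_x(\eta^\sigma)\ge\theta/2$, so the predictors along $\eta^\sigma$ are within $2\theta^2$ of $p_x$. Each letter of such a word has $\nu_{p_x}$-probability at least $\theta$, and \eqref{dg} bounds the difference in \eqref{gclose} by $C\theta$.

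\subsection*{Step 4: the drift}
We apply \eqref{dynkin} to
\[
 \Gamma=\sum_yW_yg_y,\qquad W_y=\psi(t,y)A(\bar u_{y-3k}),
\]
which vanishes at times $0$ and $2R$. The weight $W_y$ depends only on sites to the left of $y-2k$. So \eqref{dg} gives $E[W_y\partial_tg_y]=0$, and
\begin{equation}\label{drift}
 E(\partial_t+\cL)\Gamma=\sum_yE\big[B(p_y)(\partial_t+\cL)W_y\big]+\sum_{\sigma,y}E\big[c_\sigma(W_y\circ\sigma)\nabla_\sigma g_y\big].
\end{equation}
Consider the moves $\sigma\in\Sigma_x$ in the last sum. The terms with $y<x$ vanish, and the far terms are given by \eqref{far}. For $y\in I_x$, the weight $W_y\circ\sigma=W_y$ is $\cF_x$-measurable, and we replace it by $W_x+(y-x)(W_{x+1}-W_x)$. The second differences of $W$ are $O(1/(k\ell))$, except at $O(1)$ sites where they are $O(1/R)$. The replacement therefore costs $O(R^{0.8})$ after integration. The terms with $y\in I_x$ become
\[
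 E[W_xG_x]+E\Big[(W_{x+1}-W_x)\sum_{\sigma\in\Sigma_x}c_\sigma\nabla_\sigma\sum_{y\in I_x}(y-x)g_y\Big].
\]
By \eqref{means} and \eqref{gclose}, the sum over $\sigma$ has conditional mean $B'(p_x)f(p_x)+O(L\epsilon_x^{1/3})$. By Lemma \ref{local} and summation by parts,
\[
 \sum_xE[W_xG_x]=\sum_xE\big[W_x\cE_x-(W_{x+1}-W_x)\cP_{x+1}\big].
\]
In view of \eqref{Q} and \eqref{means}, the total coefficient of $W_{x+1}-W_x$ is $Q(p_x)$, up to the errors of Step 3.

As a linear function of $\eta$, the average $\bar u_y$ has a kernel whose first differences are $O(1/(k\ell))$ and whose second differences have absolute sum $O(1/(k\ell))$. Consequently
\[
 \cL A(\bar u_y)=-A'(\bar u_y)\frac{\mathsf J_y-\bar{\mathsf J}_y}\ell+O\Big(\frac1{k\ell}\Big).
\]
Now use Step 3 to replace $p$ by $u$ and $\mathsf J$ by $f(u)$, and to remove the shift by $3k$. All these errors carry a factor $O(1/\ell)$, so their total is at most $R^2\ell^{-1}L^CR^{-1/21}\le R^{0.97}$. Thus the time integral of \eqref{drift} equals $-\bbE[\Pi_B(\psi,A)|\fE]+\Xi+O(R^{0.97})$, where
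\[
 \Xi=\int E\Big[W_y\cE_y-\sum_{\sigma\text{ far from }y}c_\sigma(W_y\circ\sigma)B(p_y|p_y\circ\sigma)\Big].
\]

\subsection*{Step 5: the quadratic variation}
For $\sigma\in\Sigma_x$, we split $\nabla_\sigma\Gamma$ into three parts. The part $\sum_y(\nabla_\sigma W_y)g_y$ is $O(L/k)$. By \eqref{gclose}, the part $\sum_{y\in I_x}W_y\nabla_\sigma g_y$ has second moment at most $CL^2(E\epsilon_x^{1/3}+\ell^{-2})$, and it vanishes unless $x\in\Lambda'$.

The far part $\sum_{y\ge x+m}(W_y\circ\sigma)\nabla_\sigma g_y$ is a martingale in $y$ plus a drift. Put $\mathsf K=\sum_y\mathsf k_{\sigma,y}$. By \eqref{dg} and \eqref{logz}, the martingale contributes at most $CL\,E[c_\sigma\mathsf K]$. By \eqref{far}, the drift is at most $C\mathsf K$ in absolute value. The quantity $E[\sum_{y'\ge y}\mathsf k_{\sigma,y'}|\cF_y]$ is the relative entropy of two conditional laws, so it is at most $CL$ by \eqref{logz}. Expanding the square gives $E[c_\sigma\mathsf K^2]\le CL\,E[c_\sigma\mathsf K]$.

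Together with \eqref{total}, these bounds show that the integral on the right of \eqref{dynkin} is at most $L^CR^{2-1/21}$. We conclude that
\begin{equation}\label{mean}
 \bbE[\Pi_B(\psi,A)|\fE]=\Xi+O(R^{0.985}).
\end{equation}

\subsection*{Step 6: conclusion}
For affine $B$ we have $\Xi=0$. For $B=s$ and $A\ge0$ we have $\Xi\le0$, and $\Xi=-\int\psi\mathsf d$ if $A=1$. In general, Lemmas \ref{local} and \ref{static}(b), with \eqref{far} and \eqref{Dd}, give
\[
 |\Xi|\le CL^{14}\int\psi\mathsf d+R^{0.9}.
\]
Here we used \eqref{total} and the fact that $\psi$ varies by $O(K/R)$ over a distance $O(K)$. Therefore
\[
 \bbE[\pm\Pi_B(\psi,A)-L^{15}\cD(\psi)\,|\fE]\le CL^{15}R^{0.985}.
\]
Suppose that one of the one-sided inequalities in (i)--(iii) failed with probability at least $\frac13R^{-0.01}$. Taking this failure as $\fE$ would contradict \eqref{mean} or the last display. This proves Proposition \ref{lossy}. \qed

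\section{Removing the logarithm}\label{S5}

In this section $f\ne0$ and $n=2\deg f$. For an entropy $B$, and also for $B=f$, set
\begin{equation}\label{TB}
\begin{split}
 T_B(u,v)&=(u-v)(Q(u)-Q(v))-(B(u)-B(v))(f(u)-f(v))\\
 &=\frac12\int_u^v\!\!\int_u^v(B'(\xi)-B'(\xi'))(f'(\xi)-f'(\xi'))\,d\xi\,d\xi'.
\end{split}
\end{equation}
The quantity $T_f(u,v)/(u-v)^2$ is the variance of $f'$ on the interval between $u$ and $v$. Equivalence of norms on polynomials of bounded degree gives
\begin{equation}\label{coerc}
 T_f(u,v)\ge c|u-v|^n+cf''(u)^2|u-v|^4.
\end{equation}

\begin{lem}\label{Bstar}
There is an entropy $B_*$ with $T_{B_*}\ge cT_f$ on $[0,1]^2$.
\end{lem}

\begin{proof}
Choose $\theta>0$ so that $f''$ has no zero in $(0,2\theta]$ or in $[1-2\theta,1)$. For $\epsilon<\theta/2$, let $\zeta$ be a smooth cutoff that equals $1$ on $[2\epsilon,1-2\epsilon]$ and $0$ outside $[\epsilon,1-\epsilon]$. Define $B_*$ by $B_*'(1/2)=f'(1/2)$ and
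\[
 \chi B_*''=\zeta\chi f''+(1-\zeta)\,\epsilon\operatorname{sgn}f''.
\]
As $\epsilon\to0$ we have $B_*'\to f'$ in $L^1$, so $T_{B_*}\to T_f$ uniformly. Fix $\epsilon$ so that $T_{B_*}\ge T_f/2$ when $|u-v|\ge\theta$. A shorter interval lies in $[2\epsilon,1-2\epsilon]$ or within $2\theta$ of an endpoint. In both cases $B_*''/f''\ge c$ on it, away from zeros of $f''$, and \eqref{TB} gives the claim.
\end{proof}

The next lemma bounds the oscillation $\mathsf T^\ell_y=\sum_{x\ne y}w^\ell_{|x-y|}T_f(u_x,u_y)$ by the dissipation.

\begin{lem}\label{inter}
Assume \eqref{scales}. With probability at least $1-CR^{-0.01}$,
\begin{align}
 \int_{\supp\psi}\mathsf T^\ell&\le CR^2(L^{15}\ell/R)^{1/3},\label{osc1}\\
 \int\psi\mathsf T^\ell&\le C\ell\Big(L^{15}\cD(\psi)+R^{0.99}+R(L^{15}\ell/R)^{1/(3n)}\Big).\label{osc2}
\end{align}
\end{lem}

\begin{proof}
Apply Proposition \ref{lossy}(iii) with $B=B_*$ and $A(v)=v$. Apply it also to the process reflected in space, which satisfies (A1) and (A2), has flux $-f$, and has the same dissipation. Let $\hat u$ be the exponential average of $u$ taken to the right, and put
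\[
 Z_{yx}=Q_*(u_y)(u_y-u_x)-B_*(u_y)(f(u_y)-f(u_x)).
\]
Subtracting the two expressions \eqref{Pi} gives
\[
 \frac1\ell\int\psi\sum_{x\ne y}w_{|x-y|}Z_{yx}\le2L^{15}\cD(\psi)+2R^{0.99}+\frac CR\int_{\supp\psi}|\bar u-\hat u|.
\]
We have $Z_{yx}+Z_{xy}=T_{B_*}(u_x,u_y)$ and $|Z_{yx}|\le C|u_x-u_y|$. Symmetrizing in $x$ and $y$, and using Lemma \ref{Bstar},
\begin{equation}\label{sym}
 \frac c\ell\int\psi\mathsf T^\ell\le L^{15}\cD(\psi)+R^{0.99}+\frac CR\int_{\supp\psi}\sum_{x\ne y}w_{|x-y|}\Big(1+\frac{|x-y|}\ell\Big)|u_x-u_y|.
\end{equation}
The right side is at most $CRL^{15}$. The set $\{0<\psi<\theta\}$ has area at most $CR^2\sqrt\theta$, and the choice $\theta=(L^{15}\ell/R)^{2/3}$ gives \eqref{osc1}. By H\"older's inequality and \eqref{coerc}, the bound \eqref{osc1} controls the last term of \eqref{sym}. This gives \eqref{osc2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
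Fix an admissible $B$. Let $U=\supp a'$, and choose $\delta>0$ such that the closed $4\delta$-neighbourhood of $U$ lies in $(0,1)$ and contains no zero of $f''$. We construct bounded constants $C_R\ge0$ such that
\begin{equation}\label{ind}
 \bbP\{\Pi_B(\psi)>C_R\cD(\psi)+R^{1-\alpha}\}\le R^{-0.005}
\end{equation}
for all large powers of two $R$, uniformly in the initial law, the tent and $k$. The theorem then follows from Proposition \ref{lossy}(i).

Let $R_0$ be large. For $R_0^{1/2}\le R\le R_0$, Proposition \ref{lossy}(iii) gives \eqref{ind} with $C_R=L^{15}$. For $R>R_0$, let $r$ be the largest power of two not exceeding $R^{0.999}$, and put
\[
 M=r^{\alpha/11},\qquad\ell=r/M^5,\qquad\ell'=\ell/M.
\]
We will show that \eqref{ind} at radius $r$ implies it at radius $R$, with
\begin{equation}\label{rec}
 C_R=C_r+CL^{15}/M
\end{equation}
and $C$ independent of $R_0$. If $R_0$ is large, these increments sum to less than $1$ along any chain of radii. So the constants are bounded, and we may assume $C_r\le2L^{15}$. We take $k=\lfloor R^{1/3}\rfloor$, which satisfies \eqref{scales} at both radii. By Proposition \ref{lossy}(iv), a different $k$ changes $\Pi_B(\psi)$ and $\cD(\psi)$ by $O(R^{0.95})$, which is negligible below.

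\smallskip\noindent\emph{The good event.} Bilinear interpolation gives $\psi=\sum_i\psi_i\omega_i$. Here the $\omega_i$ are tents of radius $r$, centred at the points $z_i$ of a grid of mesh $r$, and $\psi_i=\psi(z_i)$. There are at most $CR^{0.002}$ terms. We work on the event on which the following hold:
\begin{itemize}
\item Proposition \ref{lossy}(i) for $\psi$, and (i)--(ii) for every $\omega_i$, with the finitely many $A$ used below;
\item Lemma \ref{inter} at the scales $\ell'$, $\ell$ and $M\ell$, and \eqref{lip} at the scale $\ell'$;
\item the inequality $\Pi_B(\omega_i)\le C_r\cD(\omega_i)+r^{1-\alpha}$ for all but at most $C$ indices $i$.
\end{itemize}
The first two items fail with probability $O(R^{-0.007})$. For the third, consider two tents with $|z_i-z_{i'}|\ge Cr$. Either their time intervals are disjoint, or they are far apart in space. By the Markov property in the first case, and by finite speed of propagation in the second, both inequalities fail with probability at most $2r^{-0.01}$. A union bound over pairs gives $CR^{0.004}r^{-0.01}$. So the good event fails with probability $o(R^{-0.005})$.

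Put $\cW=L^{15}(\cD(\psi)+R^{1-2\alpha})>0$. Since $2\alpha<0.001/(3n)$, Lemma \ref{inter} and \eqref{coerc} give
\begin{equation}\label{W}
 \int\psi\mathsf T^\lambda\le C\lambda\cW\quad\text{for }\lambda\in\{\ell',\ell,M\ell\},\qquad
 \frac1R\int_{\supp\psi}|u-\bar u|\le R^{1-2\alpha}.
\end{equation}

\smallskip\noindent\emph{Rough tents.} Call $i$ \emph{marginal} if $z_i$ is within distance $3r$ of the boundary of $\supp\psi$. Marginal indices have $\psi_i\le Cr/R$ and total weight $\sum\psi_i\le C$. For any other $i$, $\psi$ is comparable to $\psi_i$ on the square $\mathsf B_i$ of half-side $2r$ centred at $z_i$. Let $v$ be the exponential average of $u$ at scale $\ell'$. A non-marginal $i$ is \emph{calm} if
\[
 |v_x(t)-v_y(t)|\le\delta\qquad\text{whenever }(t,y)\in\supp\omega_i\text{ and }|x-y|\le M\ell,
\]
and it is \emph{rough} otherwise.

If $i$ is rough, then by \eqref{lip} some difference $|v_x-v_y|$ exceeds $\delta/2$ during a time $c\ell'$. At each such time, Jensen's inequality and \eqref{coerc} give $\sum T_f(u_{x'},u_{y'})\ge c\ell'^2$, where $x'$ and $y'$ range over the sites within $2M\ell$ of $y$. Hence $\int_{\mathsf B_i}\mathsf T^{M\ell}\ge c\ell'^3/(M\ell)$. The squares have bounded overlap, so \eqref{W} gives
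\begin{equation}\label{count}
 \sum_{i\text{ rough}}\psi_i\le C\frac{(M\ell)^2}{\ell'^3}\cW=\frac{CM^{10}}r\cW.
\end{equation}
Let $\phi=\sum_{i\text{ calm}}\psi_i\omega_i$. We use the induction hypothesis on the other tents. Since $\cD(\phi)\ge-CR^{0.992}$ and $r^\alpha=M^{11}$, we obtain
\begin{equation}\label{rough}
 \Pi_B(\psi-\phi)\le C_r\cD(\psi)+C\cW/M+C(1+C_r)R^{1-2\alpha}.
\end{equation}

\smallskip\noindent\emph{Calm tents.} We compare $(B,Q)$ with the pair
\begin{align*}
 \tilde B(u,\xi)&=B(\xi)+B'(\xi)(u-\xi)+a(\xi)s(u|\xi),\\
 \tilde Q(u,\xi)&=Q(\xi)+B'(\xi)(f(u)-f(\xi))+a(\xi)q(u|\xi).
\end{align*}
Since $B''=as''$, we have $\partial_\xi\tilde B=a'(\xi)s(u|\xi)$ and $\partial_\xi\tilde Q=a'(\xi)q(u|\xi)$. Moreover
\[
 (\tilde B,\tilde Q)=A_1(\xi)(1,0)+A_2(\xi)(0,1)+A_3(\xi)(u,f(u))+a(\xi)(s(u),q(u)),
\]
with $A_1,A_2,A_3$ smooth on $[0,1]$. Add the four corresponding expressions \eqref{Pi} for each calm $\omega_i$. Proposition \ref{lossy}(i)--(ii) gives
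\begin{equation}\label{comm}
 \tilde\Pi:=-\int\big[\tilde B(u,\bar u)\partial_t\phi+\tilde Q(u,\bar u)\partial_y\phi\big]
 \le\frac1\ell\int\phi\,a'(\bar u)\Theta+CR^{0.992},
\end{equation}
where
\begin{align*}
 \Theta_y&=q(u_y|\bar u_y)(u_y-\bar u_y)-s(u_y|\bar u_y)(f(u_y)-\bar f_y)\\
 &=T_s(u_y,\bar u_y)+s(u_y|\bar u_y)\sum_{i\ge1}w_if(u_{y-i}|\bar u_y).
\end{align*}
Let $\bar u_y\in U$. If $|u_x-\bar u_y|\le4\delta$, then both $T_s(u_x,\bar u_y)$ and $f(u_x|\bar u_y)$ have the sign of $f''(\bar u_y)$. Since $a'f''\le0$,
\[
 a'(\bar u_y)\Theta_y\le C\one\{|u_y-\bar u_y|>4\delta\}+C\sum_{i\ge1}w_i\one\{|u_{y-i}-\bar u_y|>4\delta\}.
\]
The average of $v$ at scale $\ell$ differs from $\bar u$ by $O(1/M)$. So on a calm tent, $|v_x-\bar u_y|\le3\delta$ for $|x-y|\le M\ell$. For such $x$, the inequality $|u_x-\bar u_y|>4\delta$ implies $|u_x-v_x|>\delta$, and hence $\mathsf T^{\ell'}_x\ge c$. The terms with $i>M\ell$ have total weight at most $e^{-cM}$. Therefore \eqref{W} and \eqref{comm} give
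\begin{equation}\label{calm}
 \tilde\Pi\le\frac C\ell\int\psi\mathsf T^{\ell'}+CR^{0.992}\le C\cW/M+CR^{0.992}.
\end{equation}

\smallskip\noindent\emph{Matching.} Let $\Delta=|u-\bar u|$ if the interval between $u$ and $\bar u$ meets $U$, and $\Delta=0$ otherwise. Integrating $\partial_\xi\tilde B$ and $\partial_\xi\tilde Q$ from $u$ to $\bar u$ gives
\[
 |\tilde B(u,\bar u)-B(u)|+|\tilde Q(u,\bar u)-Q(u)|\le C\Delta^3.
\]
Also $\Delta^4\le C\mathsf T^\ell$. This follows from Jensen's inequality and the second term of \eqref{coerc} when $u$ is within $\delta$ of $U$. Otherwise $\Delta=0$ or $\Delta\ge\delta$, and the first term applies. Next,
\[
 |\partial_t\phi|+|\partial_y\phi|\le\frac CR\one_{\supp\psi}+\frac Cr\sum_{i\text{ rough}}\psi_i\one_{\mathsf B_i}.
\]
By H\"older's inequality, \eqref{W} and \eqref{count},
\begin{align*}
 |\Pi_B(\phi)-\tilde\Pi|&\le CR^{1-2\alpha}+\frac Cr\Big(r^2\sum_{i\text{ rough}}\psi_i\Big)^{1/4}\Big(\int\psi\mathsf T^\ell\Big)^{3/4}\\
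 &\le CR^{1-2\alpha}+CM^{-5/4}\cW.
\end{align*}
Adding \eqref{rough} and \eqref{calm}, we find
\[
 \Pi_B(\psi)\le(C_r+CL^{15}/M)\cD(\psi)+CL^{15}R^{1-2\alpha}.
\]
This proves \eqref{ind} with the constant \eqref{rec}.
\end{proof}

\section{Proof of convergence to equilibrium}\label{S6}

From now on the initial law is translation ergodic with density $\rho$. We first reduce Theorem \ref{main} to a statement about block averages.

\begin{lem}\label{reduce}
There is a function $D\ge0$ with $\int_0^\infty D(t)\,dt<\infty$ such that \eqref{hell} holds for $\mu_t$, with $D_x=D(t)$, for all local $\varphi$ and almost every $t$. Moreover, Theorem \ref{main} holds if, along some sequence $N\to\infty$, there are $j\to\infty$ with $j^2=o(N)$ and
\begin{equation}\label{goal}
 \frac1N\int_{3N}^{4N}\mu_t\big(|S_0^j-\rho|\big)\,dt\to0.
\end{equation}
\end{lem}

\begin{proof}
Restrict the initial law and the dynamics to an interval $\Lambda$, as in Section \ref{S4}. Let $\mu^\Lambda_t$ be the resulting law, $H_\Lambda=\sum\mu^\Lambda\log\mu^\Lambda$, and let $D_x^\Lambda$ be defined from the whole of $\mu^\Lambda$. By \eqref{grad} and (A2), as in Step 2 of Section \ref{S4},
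\[
 H_\Lambda(t')+c\int_t^{t'}\sum_xD_x^\Lambda\le H_\Lambda(t)+C(t'-t).
\]
(If the initial law is not strictly positive, approximate it by laws that are.) At a fixed time, with probability tending to one, the restriction affects only $o(|\Lambda|)$ sites at the ends. So $H_\Lambda(t)/|\Lambda|\to h(\mu_t)$. Put $D(t)=\liminf|\Lambda|^{-1}\sum_xD_x^\Lambda(t)$. By Fatou's lemma, $h(\mu_t)$ is nonincreasing and $D$ is integrable. Averaging \eqref{hell} over translates gives the first claim.

Since $H_\Lambda=\sum_yEs(p_y)$, Lemma \ref{static}(a) gives
\[
 |h(\mu_t)-\mu_t(s(S_0^j))|\le C\big(j^{-1}+j^2D(t)\big)^{1/4}.
\]
So \eqref{goal} and monotonicity imply $h(\mu_t)\to s(\rho)$. The functional $h$ is lower semicontinuous, and $\nu_\rho$ is its only minimizer among translation invariant laws of density $\rho$. Weak convergence follows.
\end{proof}

\subsection*{Zero flux}
Suppose that $f=0$. Then $\mathsf j_0$ sums to zero over the words on $I_0$ with any given number of particles. Hence $\mathsf j_0=\sum_x\nabla_{\sigma_x}\varphi_x$, where the $\sigma_x$ are the nearest neighbour exchanges in $I_0$ and the $\varphi_x$ are local. Fix $M$, let $\ell=\lfloor M\sqrt N\rfloor$, and put $Z=\sum_x\kappa_x\eta_x$ with $\kappa_x=\ell^{-1}(1-|x|/\ell)_+$. We have
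\[
 \cL(Z-\rho)^2=2(Z-\rho)\sum_x(\kappa_{x+1}-\kappa_x)\mathsf j_x+O(\ell^{-2}),
\]
and an exchange changes $Z$ by $O(\ell^{-2})$. By \eqref{hell}, the derivative of $\mu_t((Z-\rho)^2)$ is at most $C(\sqrt{D(t)}/\ell+\ell^{-2})$. With the ergodic theorem at time zero, this gives $\mu_t((Z-\rho)^2)\le o(1)+C/M$ for $t\le4N$ and $M\ge1$.

Let $j=\lfloor N^{1/3}\rfloor$ and $Y=S_0^j-Z$. Then $Y$ is a combination of $O(\ell)$ differences $\eta_{x+1}-\eta_x$ with bounded coefficients, and $\sum_x|\nabla_{\sigma_x}Y|\le C/j$. By \eqref{hell}, $\mu_t(Y^2)\le C(\ell\sqrt{D(t)}+1/j)$. The average of this bound over $[3N,4N]$ tends to zero, because $\int_{3N}^{4N}D\to0$. Letting $M\to\infty$ proves \eqref{goal}.

\subsection*{Nonzero flux}
Suppose that $f\ne0$. We use the following form of Murat's lemma and the div-curl lemma \cite{Mur,Tar}, see also \cite{Daf}. Let $U_N$ be uniformly bounded functions on an open subset of $\R^2$, with Young measure $(\vartheta_z)$. Let $(B_i,Q_i)$, $i=1,2$, be pairs of continuous functions. Suppose that each $\partial_tB_i(U_N)+\partial_xQ_i(U_N)$ is the sum of a sequence bounded in $L^1_{\rm loc}$ and a sequence tending to zero in $H^{-1}_{\rm loc}$. Then, for almost every $z$,
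\begin{equation}\label{divcurl}
 \vartheta_z(B_1Q_2-B_2Q_1)=\vartheta_z(B_1)\vartheta_z(Q_2)-\vartheta_z(B_2)\vartheta_z(Q_1).
\end{equation}

Let $N$ run over the powers of two. Put $k=\lfloor N^{1/3}\rfloor$ and $U_N(t,x)=u^k_{\lfloor Nx\rfloor}(Nt)$. Let $r$ be the largest power of two not exceeding $N^{1-\alpha/2}$. Let $\omega_N$ be the tent of radius $r/N$ centred at the origin, normalized to have integral one. For $t\ge1$, set
\[
 e_B^N=\big(\partial_tB(U_N)+\partial_xQ(U_N)\big)*\omega_N.
\]
Then $e_B^N(z)=Nr^{-2}\Pi_B(\omega)$, where $\omega$ is the tent of radius $r$ centred at $Nz$.

\begin{lem}\label{vanish}
If $B$ is admissible, then $\bbE\int_{\mathsf K}|e_B^N|\to0$ for each compact $\mathsf K\subset(2,\infty)\times\R$. The same holds for $B=s$ and for affine $B$.
\end{lem}

\begin{proof}
By linearity, it is enough to treat the entropy $F$ equal to $s$, to an affine function, or to $B+C_*s$. Proposition \ref{lossy}, Theorem \ref{sharp} and the bound $|\Pi_F(\omega)|\le Cr$ give
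\begin{equation}\label{pos}
 \bbE(e_F^N)_+\le C(N/r)r^{-\alpha}\le CN^{-\alpha/3}.
\end{equation}
Let $b_N(t)=\bbE F(U_N(t,0))$ and $\beta_N=\int_1^2b_N$. By translation invariance, $\bbE e_F^N=(b_N*\omega_N)'$. Hence $b_N*\omega_N-CN^{-\alpha/3}t$ is nonincreasing on $[1,\infty)$. Let $T$ be a fixed power of two. By Proposition \ref{lossy}(iv),
\[
 \frac1T\int_T^{2T}b_N*\omega_N=\beta_{TN}+O(N^{-\alpha/3}).
\]
The cases $T=1$ and $T=2$ give $\beta_{2N}\le\beta_N+CN^{-\alpha/3}$, so the bounded sequence $\beta_N$ converges. Comparing the averages over $[1,2]$ and $[T,2T]$ now shows that $\int_2^T\bbE e_F^N\,dt\to0$. Together with \eqref{pos}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove \eqref{goal} for $f\ne0$. Apply \eqref{osc1} and \eqref{lip} with $R$ of order $N$ and $\ell=N^{1-\alpha/4}$. They show that $u$ is close in mean to $\bar u$, and that $\bar u$ is almost constant on scale $r$. So, for every continuous $F$,
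\begin{equation}\label{moll}
 F(U_N)-F(U_N)*\omega_N\to0\qquad\text{in }L^2_{\rm loc}((2,\infty)\times\R),\text{ in probability}.
\end{equation}
By the ergodic theorem at time zero and finite speed of propagation, for fixed $x$ and $T$,
\begin{equation}\label{mass}
 \sup_{t\le T}\Big|\int_0^x(U_N(t,y)-\rho)\,dy\Big|\le CT+o(1)\qquad\text{in probability},
\end{equation}
with $C$ independent of $x$.

Every smooth $a$ that is locally constant near the zeros of $\chi f''$ is a difference of two admissible ones. To see this, subtract from $a'$ a large multiple of $\zeta\operatorname{sgn}f''$, where $\zeta$ is a cutoff vanishing near those zeros, and add constants. Such functions $a$ are dense in $C[0,1]$. Uniform convergence of $a$ implies uniform convergence of $B$ and $Q$, suitably normalized. So there is a countable family of entropies, containing the identity, that satisfy Lemma \ref{vanish} and approximate every $B\in C^2[0,1]$ together with its flux.

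Pass to a subsequence along which Lemma \ref{vanish} and \eqref{moll} hold almost surely for this family, and \eqref{mass} holds almost surely for integer $x$ and $T$. Fix such a realization. Let $(\vartheta_z)$ be the Young measure of any further subsequence on $(2,\infty)\times\R$. Apply \eqref{divcurl} to $(u,f)$ and $(B,Q)$, for $B$ in the family. It gives $\iint T_B\,d\vartheta_z\,d\vartheta_z=0$. By approximation this holds for $B=f$, so $\vartheta_z$ is a point mass by \eqref{coerc}. The subsequence therefore converges in $L^1_{\rm loc}$ to a function $U$, and
\[
 \partial_tB(U)+\partial_xQ(U)=0\quad\text{on }(2,\infty)\times\R,\qquad\text{for all }B\in C^2[0,1].
\]
Equivalently, $(\partial_t+f'(\xi)\partial_x)\one\{U>\xi\}=0$ as a distribution in $(t,x,\xi)$. Hence, for almost every $\xi$, there is a set $E_\xi\subset\R$ with
\[
 \one\{U(t,x)>\xi\}=\one_{E_\xi}(x-f'(\xi)t)\qquad\text{almost everywhere}.
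\]

Suppose that $U>\rho$ on a set of positive measure. Choose two such levels $\rho<\xi<\xi'$ with $f'(\xi)\ne f'(\xi')$ and $|E_{\xi'}|>0$. Since $\{U>\xi'\}\subset\{U>\xi\}$, we have $x+(f'(\xi')-f'(\xi))t\in E_\xi$ for almost every $x\in E_{\xi'}$ and $t>2$. So $E_\xi$ contains a half-line, up to a null set. Then $U>\xi>\rho$ on a half-line at almost every time, which contradicts \eqref{mass}. Hence $U\le\rho$, and in the same way $U\ge\rho$.

Thus $U_N\to\rho$ in $L^1_{\rm loc}((2,\infty)\times\R)$ almost surely along the first subsequence. Bounded convergence and translation invariance give \eqref{goal} with $j=2k+1$, and Lemma \ref{reduce} completes the proof.
\end{proof}

\end{document}
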